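# The Crow and Widnall instabilities for the three-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that thin counter-rotating vortex pairs, and thin vortex rings in infinitely many windows of aspect ratio, have smooth, finite-energy, exponentially growing three-dimensional normal modes. The core may have any smooth, compactly supported, radially nonincreasing vorticity profile. For long waves on a pair we prove Crow's dispersion relation, with an error bound that is uniform down to wavenumber zero. For short waves on pairs and rings we prove the Widnall (elliptic) instability at every stationary bending wavenumber. In particular, the Moore–Saffman coupling coefficient never vanishes for these profiles.

## 1. Introduction

### 1.1 Previous results

Crow [7] predicted the long-wave instability of a vortex pair from a filament model with a cut-off. The cut-off was then determined by matched asymptotics [21].

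Widnall, Bliss and Tsai [20] explained the waves observed on vortex rings as stationary bending waves amplified by strain. This mechanism was developed by formal expansions for strained columns [17, 19] and rings [18, 22]. Its coefficients have been evaluated in closed form for uniform vorticity [12] and numerically for particular smooth profiles [10]. These works do not prove that the linearised Euler equations have the predicted eigenvalues.

The closest rigorous results are the following.

- Thin pairs and rings exist [9, 11]. There are orbital stability theorems for planar and for axisymmetric perturbations respectively [3, 4].
- A large class of single columnar vortices with decreasing vorticity is spectrally stable in three dimensions (Gallay and Smets [13]).
- Unstable eigenvalues exist for columns with axial flow (Albritton and Ożański [2]). They also exist for rings whose cross-section is already unstable in two dimensions (Albritton, Brué and Colombo [1]).
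- Geometric optics gives growth of the essential norm of the linearised evolution [6, 16], recently also for Gavrilov's flows (Dai [8]). This concerns the limit of infinite frequency and does not produce eigenvalues.

To my knowledge, neither the Crow nor the Widnall instability has previously been proved for the Euler equations.

### 1.2 Setting

Fix a smooth, radial, nonincreasing function $\Omega_0$ on $\mathbb R^2$, supported in the closed unit disc, with $\int\Omega_0=2\pi$. Put
$$\nu_0=r^{-2}\int_0^r\Omega_0(s)\,s\,ds,\qquad \Psi_0=\int_0^r\nu_0(s)\,s\,ds,\qquad \mu=\Omega_0/\nu_0 .$$
A dot denotes $r\,d/dr$. Then $0\le\mu\le2$ and $\dot\nu_0=(\mu-2)\nu_0$. Both $\Omega_0$ and $\Psi_0$ are smooth functions of $r^2$, the latter with positive derivative. Hence $\Omega_0=f(\Psi_0)$ for some $f\in C^\infty(\mathbb R)$.

We use coordinates $(x_1,x_2,z)$ in which the Euclidean metric is $dx^2+h^2dz^2$. Let $\varepsilon>0$ be small and $\Lambda=\log(1/\varepsilon)$.

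| flow | $h$ | cross-section | strain $\tau$ | error size $\delta$ |
|---|---|---|---|---|
| pair at separation $1/\varepsilon$ | $1$ | $x_2>-1/(2\varepsilon)$ | $\varepsilon^2$ | $\varepsilon^3$ |
| ring of radius $1/\varepsilon$ | $1+\varepsilon x_2$ | $x_2>-1/\varepsilon$ | $\frac38\varepsilon^2\Lambda$ | $\varepsilon^2$ |

For the pair, all velocity fields are extended by mirror symmetry under $x\mapsto x^*=(x_1,-1/\varepsilon-x_2)$. For the ring, $\varepsilon z$ is the azimuthal angle.

In Section 3 we construct smooth Euler flows, steady in a translating frame,
$$U=h^{-1}\nabla^\perp\Psi,\qquad \nabla^\perp=(-\partial_2,\partial_1).$$
Their scalar vorticity is $hf(\Psi)$ near $x=0$ and zero elsewhere in the cross-section, and $\Psi\to\Psi_0$ locally as $\varepsilon\to0$.

A *mode* with wavenumber $k>0$ and *eigenvalue* $\lambda$ is a nonzero smooth solution $e^{\lambda t}u$ of the Euler equations linearised at $U$, where
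$$u=\big(u_1(x)\partial_1+u_2(x)\partial_2\big)\cos kz-u_3(x)\sin kz\;\partial_z. \tag{1}$$
We require finite energy per period, and vorticity supported in the support of $\operatorname{curl}U$. For the ring, $k/\varepsilon$ must be an integer.

Fix $\vartheta\in[\pi/4,\pi/2)$ and let
$$\Sigma=\{\lambda:\ 0<|\lambda|\le c_0,\ |\arg\lambda|\le\vartheta\}.$$

### 1.3 Results

Let $\beta=k/\varepsilon$, let $\gamma$ be Euler's constant, and let $K_0,K_1$ be the modified Bessel functions. Define
$$\ell=\frac1{4\pi^2}\iint\Omega_0(x)\Omega_0(x')\log|x-x'|\,dx\,dx',\qquad \varpi=\frac{\beta^2}2\Big(\log\frac2k-\gamma-\ell\Big),$$
$$E_1=1-\beta^2K_0(\beta)-\beta K_1(\beta)+\varpi,\qquad E_2=1+\beta K_1(\beta)-\varpi .$$

**Theorem A (Crow instability).** *There are $c_0,C>0$ such that the following holds for the pair, for all small $\varepsilon$ and all $0<\beta\le3\Lambda^{-1/2}$. If $E_2\ge C\varepsilon^2$, there is exactly one eigenvalue in $\Sigma$. It is real, its mode is unique up to a factor, and*
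$$\lambda^2=\varepsilon^4E_1\big(E_2+O(\varepsilon^2)\big)$$
*uniformly in $\beta$. If $E_2\le-C\varepsilon^2$, there is no eigenvalue in $\Sigma$.*

In this range the series of $K_0$ and $K_1$ give
$$E_1=\tfrac12\beta^2(\Lambda+O(1)),\qquad E_2=2-\tfrac12\beta^2\Lambda+o(1). \tag{2}$$
So the whole band $0<k<(2-o(1))\varepsilon\Lambda^{-1/2}$ is unstable, and the largest of these eigenvalues is $(1+o(1))\varepsilon^2$.

For short waves, consider the system
$$\dot a=(\mu-1)a+\Big(n+\frac{k^2r^2}n\Big)c,\qquad \dot c=-(\mu+1)c+\Big(n-\frac{2\mu}n\Big)a. \tag{3}$$
It describes stationary waves with angular wavenumber $n$ on the straight column. Call $k_*>0$ a *stationary bending wavenumber* if (3), with $n=1$ and $k=k_*$, has a nonzero real solution in $L^2(r\,dr)$.

Let $\zeta$ be the solution of $(r^3\nu_0^2\zeta')'=3r\nu_0^2\zeta$ with $\zeta=O(r)$ at $0$ and $\zeta/r^3\to1$ at infinity. With $b=c+\mu a$ and $\rho=\dot\zeta/\zeta$, set
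$$N=\int_0^\infty\frac{r\mu}{\nu_0}\,a(c+2a)\,dr,\qquad D=k_*\int_0^\infty r^3c^2\,dr,$$
$$R=\frac14\int_0^\infty\zeta\,\big[\rho(a^2+b^2)+(3-(\mu-1)\rho)\,ab\big]\,dr .$$

**Theorem B (Widnall instability).** *The set of stationary bending wavenumbers is unbounded, and $N,D,R>0$ at each of them.*

*Fix such a $k_*$ and any $C_0>0$. There are $c_0,C>0$ such that the following holds for both the pair and the ring, for small $\varepsilon$ and $|k-k_*|\le C_0\tau$. Put*
$$\Delta=N^{-2}\big(R^2\tau^2-D^2(k-k_*)^2\big).$$
*If $\Delta\ge C\tau\delta$, there is exactly one eigenvalue in $\Sigma$. It is real, its mode is unique up to a factor, and $\lambda^2=\Delta+O(\tau\delta)$. If $\Delta\le-C\tau\delta$, there is no eigenvalue in $\Sigma$.*

Since $\delta/\tau\to0$, every sufficiently thin pair is unstable at $k_*$. For every large integer $m$, the ring has a growing mode with $m$ azimuthal waves whenever $|m\varepsilon-k_*|\le R\tau/(2D)$. At $\varepsilon=k_*/m$ its growth rate is
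$$\lambda=\frac{3R}{8N}\,\varepsilon^2\log\frac1\varepsilon+O(\varepsilon^2).$$

The theorems concern linear instability. They make no claim about eigenvalues outside $\Sigma$, or about rings outside these windows.

### 1.4 Method

The strategy comes from the work of Groves, Sun and Wahlén on Davey–Stewartson line solitons [15]. They treat the *steady* linearised problem at transverse wavenumber $k$ as a self-adjoint problem and locate its neutral mode by completing a square. They then continue that mode to a growing one, using Godey's theorem [14]. They handle the degenerate mean-flow component separately.

Here the neutral modes are translations ($k=0$) and stationary bending waves ($k=k_*$), and completed squares determine the signs of $N$ and $R$. The continuation needs a new argument, because the frequencies of axisymmetric waves on the core accumulate at $\lambda=0$. We straighten the streamlines exactly and solve the axisymmetric part with bounds uniform in $\lambda\in\Sigma$ and in $k$. What remains is a $2\times2$ matrix.

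## 2. The ordinary differential equations

**Lemma 1.** *For $n\ge2$, the equation $\nabla\cdot\nabla\psi=f'(\Psi_0)\psi$ has no nonzero regular decaying solution with angular wavenumber $n$. The function $\zeta$ exists and is positive, and $0<\rho\le3-\mu$.*

*Proof.* The function $r\nu_0$ solves the radial equation for $n=1$. Writing $\psi=r\nu_0\zeta_n\cos n\theta$ therefore gives
$$(r^3\nu_0^2\zeta_n')'=(n^2-1)r\nu_0^2\zeta_n .$$
The regular solution $\zeta_n\sim r^{n-1}$ is positive and has positive derivative. For $r\ge1$ it is a combination of $r^{1\pm n}$, so the coefficient of $r^{1+n}$ is positive. This proves everything except the upper bound on $\rho$.

The function $g=\nu_0\zeta/r>0$ satisfies $(r^5g')'=r^5f'(\Psi_0)g\le0$. Hence $0\ge\dot g/g=\mu-3+\rho$. ∎

**Lemma 2.** *Let $k\ge0$. The space of $L^2(r\,dr)$ solutions of (3) is trivial for $n\ge2$ and has dimension at most one for $n=1$. The stationary bending wavenumbers form an unbounded set, and $N,D,R>0$ at each of them.*

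*Proof.* From (3),
$$(ac)^{\displaystyle\cdot}=-2ac+\Big(n+\frac{k^2r^2}n\Big)c^2+\Big(n-\frac{2\mu}n\Big)a^2. \tag{4}$$
For $n\ge2$, the function $r^2ac$ is thus nondecreasing. It is also integrable against $dr/r$, so it vanishes. Then (4) gives $c=0$, and (3) gives $a=0$ for $r\ge1$. By uniqueness the solution is zero.

Let $n=1$. Near $r=0$ the matrix of (3) is $A_0+O(r^2)$, where $A_0$ has eigenvalues $0,-2$ and kernel spanned by $(1,-1)$. The associated Volterra equation gives a bounded solution with $(a,c)(0)=(1,-1)$, depending continuously on $k$. The Wronskian is a multiple of $r^{-2}$, so no independent solution is square integrable near $0$.

*Existence.* For $k>0$ and $r\ge1$, the square-integrable solutions are the multiples of $(kK_1'(kr),K_1(kr)/r)$. These decay exponentially and have $ac<0$.

Write the bounded solution as a positive multiple of $(\cos\varphi,-\sin\varphi)$, with $\varphi(0)=\pi/4$. At each zero of $a$ we have $\dot\varphi=1+k^2r^2>0$. The function $\eta=a/(r\nu_0)$ satisfies
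$$\Big(\frac{r^4\nu_0^2}{1+k^2r^2}\dot\eta\Big)^{\displaystyle\cdot}+(2\mu-1)r^4\nu_0^2\eta=0 .$$
Since $\mu(0)=2$, there is a compact interval in $(0,1)$ on which $\mu\ge1$. By Sturm comparison, the number of zeros of $a$ there tends to infinity with $k$. Hence $\varphi(1)\to\infty$.

The matching condition at $r=1$ says that $\varphi(1)$ equals, modulo $\pi$, a continuous function of $k$ with values in $(0,\pi/2)$. It therefore holds for an unbounded set of $k$.

*Positivity.* Clearly $D>0$. Add $(r^2ac/\nu_0)'$ to the integrand of $N$ and use (4). The boundary terms vanish, and
$$N=\int_0^\infty\frac r{\nu_0}\big[(a+c)^2+k_*^2r^2c^2\big]dr>0 .$$

The bracket in the definition of $R$ equals
$$(\rho(1+\mu)+3\mu)a^2+(\rho(1+\mu)+3)ac+\rho c^2.$$
Add to the integrand the total derivative
$$(r\zeta ac)'=\zeta\big[(1-2\mu)a^2+(\rho-1)ac+(1+k_*^2r^2)c^2\big]$$
and complete the square:
$$4R=\int_0^\infty\zeta\Big[(\rho+1)\Big(c+a+\frac{\rho\mu a}{2(\rho+1)}\Big)^2+\mu\Big(1-\frac{\rho^2\mu}{4(\rho+1)}\Big)a^2+k_*^2r^2c^2\Big]dr .$$
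By Lemma 1, $\rho\mu\le\mu(3-\mu)\le9/4$. The middle term is therefore nonnegative, and $R>0$. ∎

## 3. The steady flows

### 3.1 Construction

Write $B_s$ for the disc of radius $s$ about the origin, and $h'=h(x')$. The classical Green functions of $\operatorname{div}(h^{-1}\nabla)$ for the pair and the ring are
$$\mathcal G=\frac1{2\pi}\log\frac{|x-x'|}{|x^*-x'|},\qquad \mathcal G=-\frac{\sqrt{hh'}}{2\pi}\,\mathsf Q_{1/2}\Big(1+\frac{\varepsilon^2|x-x'|^2}{2hh'}\Big).$$
Near $s=0$ the Legendre functions satisfy
$$\mathsf Q_{1/2}(1+s)=-\tfrac12\mathsf P_{1/2}(1+s)\log s+\text{analytic},\qquad \mathsf P_{1/2}(1+s)=1+\tfrac38s+O(s^2),$$
and $\mathsf P_{1/2}$ is analytic.

Let $\mathcal Tg=g-g(0)-\partial_2g(0)\int_0^{x_2}h$. The subtracted terms are the stream function of a uniform flow. Among functions on $\overline{B_4}$ that are even in $x_1$, we solve
$$\Psi=\mathcal T\int_{B_4}\mathcal G(\cdot,x')\,h'f(\Psi(x'))\,dx'. \tag{5}$$
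For $\Psi$ near $\Psi_0$, the function $f(\Psi)$ is supported in $B_{3/2}$. A smooth solution of (5), extended by the right-hand side, is then a steady Euler flow in a translating frame.

Equation (5) has the form
$$\Psi=(\mathcal N_\varepsilon+\tau\mathcal S_\varepsilon)f(\Psi). \tag{6}$$
Here $\mathcal N_\varepsilon$ and $\mathcal S_\varepsilon$ depend smoothly on $\varepsilon$ near $0$, as maps from compactly supported $C^m$ functions to $C^{m+1}$, and
$$\mathcal N_0g=\frac1{2\pi}\mathcal T(\log|\cdot|*g),\qquad \mathcal S_0g=-\frac{x_1^2-x_2^2}{4\pi}\int g .$$

For the pair, take $\mathcal N_\varepsilon=\mathcal N_0$ and expand the image term in $\varepsilon$. For the ring, let $\tau\mathcal S_\varepsilon$ be the part containing $\log\varepsilon$. Before $\mathcal T$ is applied, its kernel is
$$-\frac\Lambda{2\pi}\,h'^{3/2}\Big(\sqrt h+\frac3{16}\varepsilon^2|x-x'|^2+O(\varepsilon^3)\Big).$$
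Since $\mathcal T\sqrt h=-\frac38\varepsilon^2x_2^2+O(\varepsilon^3)$ and $\int x_1g=0$, this gives the stated $\mathcal S_0$ with $\tau=\frac38\varepsilon^2\Lambda$.

Now regard $\varepsilon$ and $\tau$ as independent parameters in (6). The linearisation at $(\Psi_0,0,0)$ is the identity minus a compact operator. It is injective on angular modes $n\ge2$ by Lemma 1. It is injective on modes $0$ and $1$ because a regular solution in these modes with $\psi(0)=0$ and $\nabla\psi(0)=0$ vanishes.

The implicit function theorem in $C^2$, followed by bootstrapping, gives a solution $\Psi$ that is smooth in $(x,\varepsilon,\tau)$. It satisfies $\Psi(0)=0$, $\nabla\Psi(0)=0$, $\Psi\ge0$, and
$$\partial_\tau\Psi|_{\varepsilon=\tau=0}=-\tfrac12r\nu_0\zeta\cos2\theta. \tag{7}$$
For the pair, $\Psi=\Psi_0$ when $\tau=0$. For the ring, $\Psi$ is invariant under $(x,\varepsilon)\mapsto(-x,-\varepsilon)$, by uniqueness.

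### 3.2 Straightening the streamlines

Put $B=B_2$. We need the isochoric Morse lemma [5] with parameters.

**Lemma 3.** *There are diffeomorphisms $x=\Phi(y)$ of $\mathbb R^2$, smooth in $(y,\varepsilon,\tau)$ and equal to the identity outside $B_3$, such that on $B$ the function $\Psi\circ\Phi$ is radial and $\Phi^*(h\,dx)=dy$. Moreover $\Phi=\mathrm{id}$ when $(\Psi,h)=(\Psi_0,1)$. For the ring, $\Phi_{-\varepsilon,\tau}(-y)=-\Phi_{\varepsilon,\tau}(y)$.*

*Proof.* Write $\Psi_0=q|x|^2$ with $q>0$ smooth. Write $\Psi-\Psi_0=x\cdot E(x)x$ by Taylor's integral formula. Put $\Theta=(qI+E)^{1/2}x$ and $\Theta_0=q^{1/2}x$. Then $\Phi_1=\Theta^{-1}\circ\Theta_0$ satisfies $\Psi\circ\Phi_1=\Psi_0$.

Let $\Phi_1^*(h\,dx)=m\,dy$, and let $\bar m$ be the angular mean of $m$. Let $g$ be the smooth solution of $\partial_\theta g=m-\bar m$ with zero angular mean. The map
$$\Xi:(r,\theta)\mapsto\Big(r\Big(2\int_0^1\bar m(sr)\,s\,ds\Big)^{1/2},\ \theta+g/\bar m\Big)$$
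is smooth, including at the origin. It maps centred circles to centred circles and satisfies $\Xi^*dy=m\,dy$.

Take $\Phi=\Phi_1\circ\Xi^{-1}$, and cut off $\Phi-\mathrm{id}$ radially between $B_2$ and $B_3$. Every step commutes with $x\mapsto-x$. ∎

From now on $(r,\theta)$ are polar coordinates for $y$. On $B$,
$$U=\nu(r)\partial_\theta,\qquad dU^\flat=\Omega(r)\,dy_1\wedge dy_2,$$
where $r\nu=(\Psi\circ\Phi)'$ and $\Omega=f(\Psi\circ\Phi)\ge0$. The volume form there is $dy\,dz$.

Let $V=\partial_\tau\Phi|_{\varepsilon=\tau=0}$. On $B$ it is divergence free, so $V_r$ has zero angular mean. Differentiating the radial function $\Psi\circ\Phi$ and using (7), we find that $\partial_\tau(\Psi\circ\Phi)=0$ at $\varepsilon=\tau=0$ and
$$V_r=\tfrac12\zeta\cos2\theta\quad\text{on }B. \tag{8}$$
For the ring, $\Psi\circ\Phi$ is even in $\varepsilon$. Restoring the value of $\tau$, we obtain in both cases
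$$\nu=\nu_0+O(\delta),\qquad \Omega=\Omega_0+O(\delta)\quad\text{in }C^1(\overline B). \tag{9}$$

## 4. The eigenvalue problem on the core

Let $\mathcal H=L^2(B;\mathbb C^3)$, with the *bilinear* pairing $\langle u,v\rangle=\int_Bu\cdot v$. We represent vector fields and one-forms by their components in the coordinates $(y,z)$, as in (1). Write $u_h=(u_1,u_2)$ and $Ju=(-u_2,u_1,0)$, and set
$$\nabla_k\phi=(\nabla\phi,k\phi),\qquad Y_k=\{u\in\mathcal H:\ \operatorname{div}u_h=ku_3\}=(\nabla_kH^1_0(B))^\perp .$$
The orthogonal projection $Q$ onto $Y_k$ is norm-continuous in $k\ge0$, since it is expressed through the resolvent of the Dirichlet Laplacian on $B$.

### 4.1 The Helmholtz projection

Extend a one-form $\alpha\in\mathcal H$ by zero, apply the Helmholtz projection of the fluid domain, and restrict the resulting vector field to $B$. Call the result $\mathcal P\alpha$. Explicitly, let
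$$M=(h\circ\Phi)\det D\Phi\;\operatorname{diag}\big((D\Phi^TD\Phi)^{-1},(h\circ\Phi)^{-2}\big),$$
and let $\phi$ minimise $\int M(\alpha+\nabla_k\phi)\cdot\overline{(\alpha+\nabla_k\phi)}$ over the cross-section. Then $\mathcal P\alpha=M(\alpha+\nabla_k\phi)|_B$, and the minimum equals $\langle\mathcal P\alpha,\bar\alpha\rangle$. The operator $\mathcal P$ is real and self-adjoint, and $\mathcal P=Q\mathcal PQ$.

Let $\mathcal P^0_k$, $k\ge0$, be the same operator for $M=I$ on $\mathbb R^2$. Denote its minimiser by $w=\alpha+\nabla_k\phi$.

**Lemma 4.** *Let $k$ range over a bounded set.*

1. *$\mathcal P_k^0$ is norm-continuous for $k\ge0$ and smooth for $k>0$. On $Y_k$ we have $C^{-1}\le\mathcal P^0_k\le1$.*
2. *For the pair, $\|\mathcal P-\mathcal P_k^0\|\le C\varepsilon^2$ uniformly in $k>0$.*
3. *For both flows and $k$ bounded away from zero, $\|\mathcal P-\mathcal P^0_k\|\le C\delta^{1/2}$. For real $\alpha$,*
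$$\langle\mathcal P\alpha,\alpha\rangle=\int_{\mathbb R^2}\Big(|w|^2+\varepsilon M_1w\cdot w+\tau\big(|w|^2\operatorname{div}V-2w_h\cdot(\nabla V)w_h\big)\Big)+O(\delta\|\alpha\|^2), \tag{10}$$
*where $M_1$ is block diagonal, like $M$, and odd in $y$.*

*Proof.* (1) The Fourier symbol of the projection is bounded and is smooth in $k>0$. At $k=0$ it is continuous in $k$, uniformly on frequencies $|\eta|\ge s$. The remaining frequencies contribute $O(s)\|\alpha\|$, because $\|\hat\alpha\|_\infty\le C\|\alpha\|$. This proves continuity. The upper bound is clear.

For the lower bound, let $m$ be the mean of $\phi$ on $B_3\setminus B$. Extend $\phi-m$ from this annulus into $B$ by a bounded $H^1$ extension, and add $m$. By Poincaré's inequality the result $\tilde\phi$ satisfies
$$\|\nabla_k\tilde\phi\|_{L^2(B)}\le C\|\nabla_k\phi\|_{L^2(B_3\setminus B)}\le C\|w\|_{L^2(\mathbb R^2)}.$$
Since $\phi-\tilde\phi\in H_0^1(B)$, for $\alpha\in Y_k$ we get
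$$\|\alpha\|^2=\langle w-\nabla_k\tilde\phi,\bar\alpha\rangle\le C\|w\|_{L^2(\mathbb R^2)}\|\alpha\|.$$
Finally, $\|w\|^2_{L^2(\mathbb R^2)}=\langle\mathcal P_k^0\alpha,\bar\alpha\rangle$.

(2) Here $M=I+O(\varepsilon^2)$ uniformly. Subtracting the Euler–Lagrange equations shows that replacing $M$ by $I$ changes $\mathcal P$ by $O(\varepsilon^2)$. The flat half-plane problem is solved by reflection, with the Green function $G_k=K_0(k|x|)/2\pi$. The image contributes $O(\varepsilon^2)$, because
$$|\nabla^2G_k|+k|\nabla G_k|+k^2G_k\le C|x|^{-2}.$$

(3) Now $|\phi|+|w|\le Ce^{-|y|/C}\|\alpha\|$ for $|y|\ge3$. Let $\chi$ be a cut-off equal to $1$ on $B_{1/(8\varepsilon)}$ and supported in $B_{1/(4\varepsilon)}$. Put $\tilde w=\alpha+\nabla_k(\chi\phi)$, and write $\|v\|_M^2=\int Mv\cdot\bar v$.

On $\operatorname{supp}\chi$, the matrix $M$ is comparable to $I$ and $|M-I|\le C\delta^{1/2}(1+|y|)$. Also $\operatorname{div}\tilde w_h-k\tilde w_3$ is exponentially small in $1/\varepsilon$. Hence, for all test functions $\varphi$,
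$$\Big|\int M\tilde w\cdot\nabla_k\varphi\Big|\le C\delta^{1/2}\|\alpha\|\,\|\nabla_k\varphi\|_M .$$
The true minimiser is therefore within $C\delta^{1/2}\|\alpha\|$ of $\tilde w$ in $\|\cdot\|_M$. This gives the norm bound. By Pythagoras' theorem, the minimum is $\|\tilde w\|_M^2+O(\delta\|\alpha\|^2)$.

On $\operatorname{supp}\chi$, Taylor's formula gives
$$M=I+\varepsilon M_1+\tau\big((\operatorname{div}V)I-\operatorname{diag}(\nabla V+\nabla V^T,0)\big)+O(\delta(1+|y|^2)).$$
By Lemma 3, $M_1=0$ for the pair and $M_1$ is odd for the ring. This proves (10). ∎

In the regimes of Theorems A and B, $\mathcal P$ thus has a uniformly bounded inverse on $Y_k$. We write $\mathcal P^{-1}$ for this inverse, extended by the identity on $Y_k^\perp$. We use the same convention for $\mathcal P_k^0$.

### 4.2 Displacements

Let $L\xi=[U,\xi]$. With $\partial_\theta$ acting on polar components,
$$L\xi=\nu\,\partial_\theta\xi-r\nu'\xi_r\,e_\theta .$$
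The group $e^{-tL}$ is push-forward by the flow of $U$. It preserves $Y_k$ and grows polynomially on each $H^m(B)$. So $(\lambda+L)^{-1}$ preserves these spaces when $\operatorname{Re}\lambda>0$. Integration by parts in $\theta$ gives
$$\langle\Omega J\xi,(L-\lambda)\eta\rangle=\langle(L+\lambda)\xi,\Omega J\eta\rangle. \tag{11}$$

Define
$$\mathcal K=\mathcal P\Omega J,\qquad \mathcal A(\lambda)=\mathcal P^{-1}+Q\,\Omega J(\lambda+L)^{-1}Q,\qquad H(\xi,\eta)=\langle(L+\mathcal K)\xi,\Omega J\eta\rangle .$$
The form $H$ is the Kelvin–Arnold second variation of the energy. It is symmetric and depends only on $\xi_h$ and $\eta_h$.

For $\xi\in Y_k$, the curl of $\Omega J\xi$ has components $k\Omega\xi_h$ and $\xi_h\cdot\nabla\Omega+k\Omega\xi_3$, up to sign. By elliptic regularity,
$$\mathcal K:\ Y_k\cap H^m(B)\to H^{m+1}(B)\quad\text{is bounded}. \tag{12}$$
The same holds for $\mathcal P_k^0\Omega_0J$, including at $k=0$.

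**Lemma 5.** *For $\operatorname{Re}\lambda>0$, restriction to $B$ is a bijection from the modes with eigenvalue $\lambda$ onto $\ker\mathcal A(\lambda)\setminus\{0\}$.*

*Proof.* The linearised Euler equations say that $u$ is divergence free and
$$(\lambda+\mathcal L_U)u^\flat+i_u\,dU^\flat\ \text{ is exact}. \tag{13}$$
Here $\mathcal L_U$ is the Lie derivative. We have $\mathcal L_UdU^\flat=0$, and the components of $i_\xi dU^\flat$ are $\Omega J\xi$. The equation $\mathcal A(\lambda)u=0$ means that $u\in Y_k$ and $u=-\mathcal K\xi$, where $\xi=(\lambda+L)^{-1}u$.

Suppose this equation holds. By (12) and bootstrapping, $\xi$ is smooth. Extend $u$ as minus the Helmholtz projection of $i_\xi dU^\flat$. Then $u$ is smooth, has finite energy, and has vorticity supported in the core. Since $(\lambda+\mathcal L_U)i_\xi dU^\flat=i_udU^\flat$, it satisfies (13).

Conversely, let $u$ be a mode and put $v=u^\flat+i_\xi dU^\flat$. Then $dv$ is supported in the core, and $(\lambda+\mathcal L_U)dv=0$ by (13). The derivative of the flow grows only polynomially there, so $dv=0$. As $k\ne0$, it follows that $v=\nabla_k(v_3/k)$. Thus $u$ is minus the Helmholtz projection of $i_\xi dU^\flat$. ∎

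## 5. Reduction to a $2\times2$ matrix

In this section $k_*$ is either $0$ or a stationary bending wavenumber. Let $\Pi$ be the average over rotations and $\mathcal H_\perp=\ker\Pi$.

On the angular mode $e^{in\theta}$, the operator $\lambda+L$ is a triangular matrix with diagonal entries $\lambda+in\nu$. Hence $(\lambda+L)^{-1}$ is bounded on $\mathcal H_\perp$ for all small $\lambda$. It converges in norm to $L_0^{-1}$ as $(\varepsilon,\lambda)\to0$, where $L_0$ is built from $\nu_0$. Define
$$\mathcal A_*=(\mathcal P^0_{k_*})^{-1}+Q\,\Omega_0JL_0^{-1}Q\quad\text{on }\mathcal H_\perp ,$$
with $Q$ taken at $k_*$.

**Lemma 6.** *The operator $\mathcal A_*$ is self-adjoint and Fredholm. Its kernel has a basis $L_0\xi_1^*,L_0\xi_2^*$. If $k_*=0$, then $\xi_j^*=e_j$ are the constant unit vectors. If $k_*>0$, then*
$$(\xi_1^*)_h=\frac a{\nu_0}\sin\theta\,e_r+\frac{c+2a}{\nu_0}\cos\theta\,e_\theta, \tag{14}$$
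*and $\xi_2^*$ is the rotation of $\xi_1^*$ by $\pi/2$.*

*Proof.* Self-adjointness follows from (11). The second term of $\mathcal A_*$ is compact, by (12) and the identity $Q=(\mathcal P^0_{k_*})^{-1}\mathcal P^0_{k_*}$.

Write $k=k_*$. Kernel elements are exactly the restrictions of fields $u\in L^2(\mathbb R^2)$ with zero rotational average that satisfy
$$u=-\Omega_0J\xi+\nabla_k\phi,\qquad L_0\xi=u,\qquad \operatorname{div}u_h=ku_3 .$$
By rotation and reflection symmetry it suffices to consider
$$u_r=a\cos n\theta,\qquad u_\theta=-b\sin n\theta,\qquad \phi=\frac{rc}n\cos n\theta,\qquad n\ge1. \tag{15}$$
The second equation and the $\theta$-component of the first give
$$\xi_r=\frac a{n\nu_0}\sin n\theta,\qquad b=c+\frac{\mu a}n,\qquad \xi_\theta=\frac{c+2a/n}{n\nu_0}\cos n\theta .$$
The divergence condition and the $r$-component of the first equation are then the two equations (3).

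Conversely, the square-integrable solutions of (3) with $n=1$ are bounded at the origin, so they give distributional solutions on $\mathbb R^2$. Lemma 2 now proves the claim for $k_*>0$, and shows that the kernel has dimension at most two for $k_*=0$.

Let $G_0=-\frac1{2\pi}\log|x|$. For any smooth compactly supported $g$,
$$\partial_j(-\nabla^\perp G_0*g)=gJe_j+(\nabla^2G_0*g)Je_j, \tag{16}$$
because $JS+SJ=(\operatorname{tr}S)J$ for symmetric $2\times2$ matrices $S$. With $g=\Omega_0$, this says $(L_0+\mathcal P_0^0\Omega_0J)e_j=0$. ∎

**Proposition 7.** *Let $\xi_1,\xi_2\in Y_k$ be real and uniformly bounded in $\mathcal H$, with $L\xi_j\to L_0\xi^*_j$ as $(\varepsilon,k)\to(0,k_*)$. Put $m_j=\|(L+\mathcal K)\xi_j\|$. If $c_0$, $\varepsilon$ and $|k-k_*|$ are small, there is a $2\times2$ matrix $\mathcal M(\lambda)$, analytic on $\Sigma$ and real for real $\lambda$, such that $\dim\ker\mathcal M(\lambda)=\dim\ker\mathcal A(\lambda)$ and, uniformly,*
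$$\mathcal M_{ij}=H(\xi_j,\xi_i)+\lambda\langle\xi_j,\Omega J\xi_i\rangle+O\big((|\lambda|+m_i)(|\lambda|+m_j)\big). \tag{17}$$

*Proof.* Let $\mathcal A'$ be $\mathcal A$ with $\mathcal P$ replaced by $\mathcal P_k^0$, keeping the exact $\Omega$ and $\nu$. By Lemma 4, $\|\mathcal A-\mathcal A'\|\to0$ uniformly in $\lambda$. The operator $\mathcal A'$ commutes with $\Pi$.

*Step 1: the axisymmetric part.* We show that $\mathcal A'$ has a uniformly bounded inverse on $\Pi\mathcal H$ for $\lambda\in\Sigma$. It is the identity on $Y_k^\perp$, so consider $\mathcal A'u=g$ in $\Pi Y_k$.

Split $u=u_\theta e_\theta+u_p$. Both $Q$ and $\mathcal P_k^0$ preserve this splitting, and both are the identity on the first summand. For $\xi=(\lambda+L)^{-1}u$ we have
$$\xi_r=\frac{u_r}\lambda,\qquad \xi_\theta=\frac{u_\theta}\lambda+\frac{r\nu'u_r}{\lambda^2}.$$
Put $\kappa^2=\Omega(\Omega-r\nu')$. The equation becomes
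$$u_\theta=g_\theta-\frac{\Omega u_r}\lambda,\qquad (\mathcal P_k^0)^{-1}u_p+\lambda^{-2}Q(\kappa^2u_re_r)=g_p+\lambda^{-1}Q(\Omega g_\theta e_r).$$
By (9), $\Omega-r\nu'=2\nu_0+O(\delta)$. Hence $\kappa^2\ge0$ and $\Omega\le C\kappa$.

Pair the second equation with $\bar u_p$, multiply by $\lambda/|\lambda|$, and take real parts. This gives
$$\cos\vartheta\,\big(\|u_p\|^2+\|\kappa u_r/\lambda\|^2\big)\le C\|g\|\big(\|u_p\|+\|\kappa u_r/\lambda\|\big).$$
So $u_p$ and $\kappa u_r/\lambda$, and therefore $u_\theta$, are bounded by $C\|g\|$. The same coercivity gives existence, by the Lax–Milgram lemma.

*Step 2: the complement of the kernel.* On $\mathcal H_\perp$, $\mathcal A'\to\mathcal A_*$ in norm as $(\varepsilon,k,\lambda)\to(0,k_*,0)$. Let $W$ be the orthogonal complement of $\ker\mathcal A_*$ in all of $\mathcal H$, and let $\pi$ be the projection onto $W$. By Step 1 and Lemma 6, $\mathcal A_W=\pi\mathcal A|_W$ has a uniformly bounded inverse for $\lambda\in\Sigma$.

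*Step 3: the Schur complement.* Put
$$u_j^\pm=(L\pm\lambda)\xi_j,\qquad r_j^\pm=u_j^\pm+\mathcal K\xi_j .$$
Then $\|r^\pm_j\|\le C(|\lambda|+m_j)$. For each sign, $\mathcal H=\operatorname{span}(u_1^\pm,u_2^\pm)\oplus W$. The definitions and (11) give
$$\mathcal Au_j^+=\mathcal P^{-1}r_j^+,\qquad \langle\mathcal Av,u_i^-\rangle=\langle v,\mathcal P^{-1}r_i^-\rangle\quad(v\in\mathcal H).$$

Write $u=\sum p_ju_j^++v$ with $v\in W$, and test $\mathcal Au=0$ against $W$ and against $u_1^-,u_2^-$. Eliminating $v$ leaves $\mathcal Mp=0$, where
$$\mathcal M_{ij}=-\langle\mathcal P^{-1}r_j^+,u_i^-\rangle+\langle\mathcal A_W^{-1}\pi\mathcal P^{-1}r_j^+,\mathcal P^{-1}r_i^-\rangle .$$
Since $u_i^-=r_i^--\mathcal P\Omega J\xi_i$, this equals $\langle r_j^+,\Omega J\xi_i\rangle+O(\|r_j^+\|\|r_i^-\|)$, which is (17). ∎

**Lemma 8.** *Let $\Delta$ be real, with $|\Delta|\le Cs^2$ and $0<s\le Ct$. Let $F$ be analytic on $\Sigma$ and real on the real axis, with*
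$$F(\lambda)=\lambda^2-\Delta+O\big((|\lambda|+s)^2(|\lambda|+t)\big). \tag{18}$$
*Take $c_0$ small, and then $t$ small. There is $C'$ with the following properties. If $\Delta\ge C's^2t$, then $F$ has exactly one zero in $\Sigma$. It is simple and real, and $\lambda^2=\Delta+O(s^2t)$. If $\Delta\le-C's^2t$, then $F$ has no zero in $\Sigma$.*

*Proof.* At a zero, absorbing the error term gives $|\lambda|\le Cs$. Hence $\lambda^2=\Delta+O(s^2t)$.

If $\Delta<0$, then $|\lambda^2-\Delta|\ge|\Delta|\sin2\vartheta$ on $\Sigma$, which gives the last claim.

If $\Delta\ge C's^2t$, apply Rouché's theorem in the variable $\lambda^2$ on the disc $|\lambda^2-\Delta|\le\Delta/2$. This disc contains every zero. The unique zero is real by conjugation symmetry. ∎

By Lemma 5 and Proposition 7, it remains to verify (18) for a constant multiple of $\det\mathcal M$. At a simple zero of the determinant, the kernel is one-dimensional.

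## 6. Proof of Theorem B

The first assertion is contained in Lemma 2.

Let $\xi_j\in Y_k$ be $\xi_j^*$ with its third component multiplied by $k_*/k$. We have $\tau^2\le C\delta$. So (9) and Lemma 4 give $m_j^2\le C\delta$. By (14),
$$\langle\xi_2,\Omega J\xi_1\rangle=2\pi N+O(\delta).$$

We compute $H(\xi,\xi)$ for $\xi=\xi_1\cos\theta_0+\xi_2\sin\theta_0$, which is $\xi_1$ rotated by $\theta_0$. It vanishes at $(\varepsilon,k)=(0,k_*)$. By (9), we may replace $\nu,\Omega$ by $\nu_0,\Omega_0$ at a cost of $O(\delta)$. It remains to expand the three terms of (10) with $\alpha=\Omega_0J\xi$. At $k=k_*$, the field $-w$ is given by (15) with $n=1$ and with $\theta$ replaced by $\theta-\theta_0$.

*The first term.* By the minimising property of $\phi$, its derivative in $k$ at $k_*$ is $2k_*\int\phi^2=2\pi D$.

*The second term.* For every $k$, the Cartesian components of $w_h$ are even in $y$, and $w_3$ is odd. Since $M_1$ is odd and block diagonal, this term vanishes.

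*The third term.* We may evaluate it at $k_*$, at a cost of $O(\tau^2)$. Define on $\mathbb R^2$ the divergence-free field
$$V^\sharp=\tfrac12\zeta\cos2\theta\,e_r-\tfrac14(r\zeta)'\sin2\theta\,e_\theta .$$
By (8), $V-V^\sharp$ is the sum of a field $v(r)e_\theta$ and a field of polynomial growth that vanishes on $B$.

The first field contributes nothing, because $w_rw_\theta$ has zero angular mean. The second contributes nothing after integration by parts. Indeed, for $r>1$ we have $w=\nabla_k\phi$ with $\nabla\cdot\nabla\phi=k^2\phi$, so the tensor $|w|^2I-2w_h\otimes w_h$ is divergence free there. We may therefore replace $V$ by $V^\sharp$.

The equation for $\zeta$ reads $r\zeta''=3\zeta/r-(2\mu-1)\zeta'$. Using it, the symmetric part $S$ of $\nabla V^\sharp$ is
$$S_{rr}=-S_{\theta\theta}=\frac{\zeta\rho}{2r}\cos2\theta,\qquad 2S_{r\theta}=-\frac\zeta{2r}\big(3-(\mu-1)\rho\big)\sin2\theta .$$
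Integration in $\theta$ gives $\int w_h\cdot Sw_h=\pi R\cos2\theta_0$.

Altogether,
$$H(\xi,\xi)=2\pi\big(D(k-k_*)-R\tau\cos2\theta_0\big)+O(\delta).$$
By polarisation and (17),
$$\frac{\mathcal M}{2\pi}=\begin{pmatrix}D(k-k_*)-R\tau&N\lambda\\-N\lambda&D(k-k_*)+R\tau\end{pmatrix}+O(\delta+|\lambda|^2).$$
Therefore
$$\frac{\det\mathcal M}{(2\pi N)^2}=\lambda^2-\Delta+O\big((\tau+|\lambda|)(\delta+|\lambda|^2)\big).$$
This is (18) with $s=\tau$ and $t=\delta/\tau\to0$. Lemma 8 completes the proof. ∎

## 7. Proof of Theorem A

Here $k_*=0$. Put $s_1=\varepsilon^2\sqrt{E_1}$ and $s_2=\varepsilon^2$. By (2) and the bound on $\beta$,
$$k^2\Lambda+k\varepsilon\le Cs_1\le C^2s_2,\qquad k^2\log(1/k)\le C\varepsilon^2. \tag{19}$$

Let $\omega(x)=f(\Psi(x))$ be the vorticity of the core at the origin, extended by zero. Put $\omega^*(x)=\omega(x^*)$ and $\Gamma=\int\omega$. The function $\omega$ is even in $x_1$, and $\omega=\Omega_0+O(\varepsilon^2)$. In particular $\Gamma=2\pi+O(\varepsilon^2)$.

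**Step 1: rigid translations.** Let $\xi_j^0=(D\Phi)^{-1}e_j\in Y_k$ and $r_j=(L+\mathcal K)\xi_j^0$. In the original coordinates $x$, the field $L\xi_j^0$ is $-\partial_jU$, and $\mathcal K\xi_j^0$ is $\omega Je_j+\nabla_k\phi_j$, where
$$\phi_1=\partial_2G_k*(\omega-\omega^*),\qquad \phi_2=-\partial_1G_k*(\omega+\omega^*).$$
Let $g=G_k-G_0$. Applying (16) to $\omega-\omega^*$ gives, in these coordinates,
$$(r_1)_h=\nabla\partial_2g*(\omega-\omega^*),\qquad (r_2)_h=-\nabla\partial_1\big(g*\omega+(g+2G_0)*\omega^*\big),\qquad (r_j)_3=k\phi_j. \tag{20}$$

For $k|x|\le1$, which covers all distances that occur, the series of $K_0$ gives
$$\nabla^2g=\frac{k^2}{4\pi}\Big[\Big(\log\frac2{k|x|}-\gamma+\frac12\Big)I-\frac{x\otimes x}{|x|^2}\Big]+O\Big(k^4|x|^2\log\frac2{k|x|}\Big), \tag{21}$$
$$|\nabla^mg|\le Ck^2|x|^{2-m}\qquad(m=3,4). \tag{22}$$
In $(r_1)_h$ the terms containing $\log k$ cancel, because $\int(\omega-\omega^*)=0$. Thus
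$$\|(r_1)_h\|\le Ck^2\Lambda\le Cs_1,\qquad \|(r_2)_h\|\le Cs_2 .$$

Since $|\nabla G_k|\le C/|x|$, we have $\|(r_j)_3\|\le Ck$. Moreover, up to sign, $\phi_j\circ\Phi$ differs by $O(\varepsilon)$ from a first derivative of the radial function $G_k*\Omega_0$. Such a derivative has zero angular mean. Hence $\|\Pi(r_j)_3\|\le Ck\varepsilon\le Cs_1$.

**Step 2: their energies.** Put $H_{ij}^0=H(\xi_j^0,\xi_i^0)$. By (20) and evenness in $x_1$, we have $H^0_{12}=0$ and
$$H^0_{11}=\int\omega\,\partial_2^2g*(\omega-\omega^*),\qquad H^0_{22}=\int\omega\,\partial_1^2\big(g*\omega+(g+2G_0)*\omega^*\big).$$

For the self-interaction we use (21). The coefficient of $\log k$ is exactly proportional to $\Gamma^2$. In the other terms, replacing $\omega$ by the radial function $\Omega_0$ costs $O(k^2\varepsilon^2)$. So, for $i=1,2$,
$$\int\omega\,\partial_i^2g*\omega=\frac{\Gamma^2\varepsilon^2}{2\pi}\varpi+O(k^2\varepsilon^2).$$

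For the image terms, expand the kernels about the point $(0,1/\varepsilon)$. At that point
$$2\pi\partial_2^2g=\varepsilon^2\big(\beta^2K_0(\beta)+\beta K_1(\beta)-1\big),\qquad 2\pi\partial_1^2(g+2G_0)=-\varepsilon^2\big(1+\beta K_1(\beta)\big).$$
The first moments of $\omega$ are $O(\varepsilon^2)$. By (22), the Taylor errors are $O(k^2\varepsilon^2)$ for $g$ and $O(\varepsilon^4)$ for $G_0$. Adding the terms, and only then replacing $\Gamma$ by $2\pi$, we obtain
$$H_{11}^0=2\pi\varepsilon^2E_1+O(s_1^2),\qquad H_{22}^0=-2\pi\varepsilon^2E_2+O(s_2^2). \tag{23}$$

**Step 3: a corrector.** The third components of the $r_j$ are too large for (17) to give the stated accuracy, so we remove their non-axisymmetric parts. Put
$$\eta_j=-L^{-1}(1-\Pi)r_j\in Y_k,\qquad \xi_j=\xi_j^0+\eta_j .$$
The operator $L$ does not mix the third component with the first two. Hence $\|(\eta_j)_h\|+\|(L\eta_j)_h\|\le Cs_j$. Since $\mathcal K$ and $H$ depend only on the first two components,
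$$m_j=\|\Pi r_j+\mathcal K\eta_j\|\le Cs_j,\qquad H(\xi_j,\xi_i)=H^0_{ij}+O(s_is_j).$$
Also $\langle\xi_2,\Omega J\xi_1\rangle=2\pi+O(\varepsilon^2)$, and $L\xi_j\to L_0e_j$ uniformly in $\beta$.

**Step 4: the determinant.** Put $d_j=|\lambda|+s_j$. Proposition 7 and (23) give
$$\frac{\mathcal M}{2\pi}=\begin{pmatrix}\varepsilon^2E_1+O(d_1^2)&\lambda+O(d_1d_2)\\-\lambda+O(d_1d_2)&-\varepsilon^2E_2+O(d_2^2)\end{pmatrix}.$$
Both $E_1$ and $E_2$ are bounded, and $\sqrt{E_1}\,d_2\le Cd_1$. Therefore
$$\frac{\det\mathcal M}{4\pi^2}=\lambda^2-\varepsilon^4E_1E_2+O(d_1^2d_2).$$
This is (18) with $s=s_1$, $t=s_2$ and $\Delta=\varepsilon^4E_1E_2$. Lemma 8 completes the proof. ∎
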